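\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{conjecture}{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bA}{\mathbf A}
\newcommand{\bP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
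\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cl}{Cl}

\title{Int-Amplified Endomorphisms and Split Toric Fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complex projective variety of klt type with an int-amplified endomorphism has a quasi-\'etale Galois cover whose Albanese morphism is a split toric fibration. Jiang and Luo obtained this for Galois endomorphisms of smooth varieties. We remove both hypotheses, and so answer a question of Meng and Zhong in full. An example shows that, without the Galois hypothesis, the toric boundary need not descend from the cover.
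\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The base field is $\bC$ throughout.

A surjective endomorphism $f$ of a projective variety is \emph{int-amplified} if $f^*H-H$ is ample for some ample divisor $H$. Polarized endomorphisms, for which $f^*H\sim qH$ with $q>1$, are a special case. The basic examples live on abelian varieties and on toric varieties. A \emph{split toric fibration} combines the two: it is a bundle $P\times^TF\to A$, where $F$ is a normal projective toric variety with torus $T$ and $P$ is a principal $T$-bundle over an abelian variety $A$. A normal variety $X$ is \emph{of klt type} if $(X,\Delta)$ is klt for some $\Delta\geq0$.

\begin{conjecture}
A projective variety of klt type with an int-amplified endomorphism has a finite quasi-\'etale cover which is a toric fibration over an abelian variety.
\end{conjecture}

For $\bQ$-factorial varieties this is \cite[Question~6.4]{MZ24}. A polarized version is recorded as folklore in \cite{MYY25}. It contains Fakhruddin's question on rationally connected manifolds \cite[Question~4.4]{Fakh03} and the conjecture on Fano manifolds of Picard number one \cite[Conjecture~1.1]{HN11}.

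Special cases were settled for smooth surfaces \cite{Nak02}, homogeneous spaces \cite{PS89}, Fano threefolds \cite{MZZ22}, and further Fano manifolds \cite{HN11,KT25}. In arbitrary dimension, Meng \cite{Meng20} and Yoshikawa \cite{Yosh21} showed that a $\bQ$-factorial klt variety with such an endomorphism has a quasi-\'etale cover of Fano type over its Albanese variety. Yoshikawa has recently proved that the varieties in the conjecture are of Calabi--Yau type \cite{Yosh26}. Toric fibrations were obtained under one of two additional assumptions. The first is that $f$ ramifies only along a totally invariant divisor \cite{HN11,MZ24,MYY25,MYY24}. The second, due to Jiang and Luo \cite[Theorem~1.1]{JL26}, is that $X$ is smooth and $f$ is Galois.

Our main theorem proves the conjecture, with a split fibration.

\begin{theorem}\label{thm: main}
Let $X$ be a projective variety of klt type and $f:X\to X$ an int-amplified endomorphism. Then there is a finite quasi-\'etale Galois cover $\widetilde X\to X$, to which $f$ lifts, such that the Albanese morphism of $\widetilde X$ is a split toric fibration $\widetilde X\cong P\times^TF\to A$.
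\end{theorem}

The hypothesis on singularities cannot be weakened, since a finite quotient of $P\times^TF$ is of klt type. For smooth varieties we obtain the following form of \cite[Theorem~1.1]{JL26}, with no Galois hypothesis.

\begin{theorem}\label{thm: smooth}
Let $f$ be an int-amplified endomorphism of a smooth projective variety $X$. The maximal rationally connected fibration of $X$ is represented by a smooth morphism $h:X\to C$, and there is a finite \'etale Galois cover $A\to C$ by an abelian variety such that $X\times_CA\to A$ is a split toric fibration. Moreover, $f$ descends to an \'etale int-amplified endomorphism of $C$.
\end{theorem}

When $f$ is Galois, Jiang and Luo also descend a toric boundary to $X$. Example~\ref{ex: boundary} shows that this is impossible in general.

\begin{corollary}\label{cor: rc}
A variety of Fano type with an int-amplified endomorphism is a quasi-\'etale quotient of a toric variety. A smooth projective rationally connected variety with such an endomorphism is toric. A Fano manifold of Picard number one with an endomorphism of degree greater than one is a projective space.
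\end{corollary}

\noindent\textbf{Outline of the proofs.} As in \cite{JL26}, we show that the Cox ring of a fiber is polynomial, and then we split the relative Cox algebra. No group is available for either task.

The first task is Theorem~\ref{thm: cone}, on graded factorial rings with an expanding endomorphism. In Section~\ref{sec: split} we produce derivations by taking traces, and use them to split off variables. This reduces the problem to $\bZ$-graded rings, where there is a dichotomy. If the iterates contract valuations at the maximal rate, Section~\ref{sec: val} finds a totally invariant divisor over the cone, and Section~\ref{sec: split} applies again. Otherwise, Section~\ref{sec: tensors} uses ramification to construct many symmetric tensors of negative degree. The affinization of the cotangent bundle is then a symplectic variety, and a dimension count on it produces coordinates. The second task is carried out in Section~\ref{sec: bundles}, by applying the same dichotomy to the generic fiber over the abelian variety.

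Several ideas come from elsewhere. Traces of forms and of vector fields are used in \cite{KT25,JL26}. The boundaries $\Delta_k$ below come from \cite{FG12,Yosh21}. Yoshikawa \cite{Yosh26} constructs eigenvaluations as unique minimizers and then perturbs them to divisors. Section~\ref{sec: val} has the same pattern, and is included because we need it for semilinear maps. The use of Jordan's theorem in Proposition~\ref{prop: divisor} follows \cite{MYY25}. Proposition~\ref{prop: symplectic} is modeled on the dimension estimate for flips \cite[Lemma~5-1-17]{KMM87} and on contractions of contact manifolds \cite{KPSW00}. The affineness of a space of finite maps was exploited for projective bundles by Amerik \cite{Ame03}.

\section{Preliminaries}

We use the terminology of \cite{KM98}. An open subset is \emph{big} if its complement has codimension at least two.

\subsection{Expanding cones}

\begin{definition}
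A \emph{cone} is $Z=\Spec R$, where $R$ is a normal finitely generated $\bC$-domain graded by a lattice $\Lambda$, with $R_0=\bC$, whose degrees generate $\Lambda$ and span a pointed cone. Its \emph{rank} is the rank of $\Lambda$. An \emph{expanding endomorphism} is a finite injective ring homomorphism $\ph:R\to R$ which restricts to an automorphism of $\bC$ and satisfies $\ph(R_\chi)\subseteq R_{M\chi}$, where all eigenvalues of $M\in\mathrm{End}(\Lambda)$ have modulus greater than one. A cone with such an endomorphism is \emph{admissible} if it is klt and factorial and $Z_\reg$ is simply connected.
\end{definition}

We allow $\ph$ to be semilinear in order to include geometric generic fibers, whose ground field is abstractly isomorphic to $\bC$. Such a map is a morphism from $Z$ to a conjugate variety, so degrees, discrepancies and intersection numbers behave as usual. We write $\ph$ also for the map $Z\to Z$. Ideals, divisors and valuations on a cone are taken to be homogeneous. A subvariety is \emph{totally periodic} if it equals its inverse image under an iterate. The map $M$ preserves the cone of degrees, so an iterate preserves each of its faces.

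Suppose that $Z$ is klt and Gorenstein, and let $\omega_0$ be a homogeneous generator of its canonical module. Define the Jacobian $J$ by $\ph^*\omega_0=J\omega_0$. Put $d=\deg\ph$ and $x_{(k)}=x\,\ph(x)\cdots\ph^{k-1}(x)$, so that $J_{(k)}$ is the Jacobian of $\ph^k$. Let $\Tr_k$ and $\Nm_k$ be the trace and norm of $\ph^k$. Thus $\Tr=\Tr_1$ satisfies $\Tr(\ph(x)y)=x\Tr(y)$ and $\Tr(R/J)\subseteq R$. Consequently,
\begin{equation}\label{eq: trace}
\delta^c:=\Tr\circ(c\delta)\circ\ph\in\Der R\qquad\text{for }\delta\in\Der R,\ c\in J^{-1}R.
\end{equation}
If $t$ is homogeneous and $\delta t=1$, we may take $\delta$ homogeneous. It is then locally nilpotent, and $R\cong(R/t)[t]$.

Write $a(v)$ for log discrepancy and $\ph_*v=v\circ\ph$. Then
\begin{equation}\label{eq: discrepancy}
a(\ph^k_*v)=a(v)+v(J_{(k)}).
\end{equation}
Put $\Delta_k=d^{-k}\dv\Nm_k(J_{(k)})$. The log discrepancy of $v$ for $(Z,\Delta_k)$ is a weighted mean of the $a(v')$ with $\ph^k_*v'=v$. Hence $(Z,\Delta_k)$ is klt.

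\begin{lemma}\label{lem: local degree}
Let $\fp\neq0$ be a totally invariant prime of a cone with an expanding endomorphism. The local degree $d_\fp$ of $\ph$ at $\fp$ exceeds one. If the cone is klt and Gorenstein, then $J\in\fp$.
\end{lemma}

\begin{proof}
For an invariant subcone $W$, and a functional $\xi$ positive on the nonzero degrees, put
$$\vol_W(\xi)=\lim_{\ep\to0}\ep^{\dim W}\sum_\chi\dim\cO(W)_\chi\,e^{-\ep\xi(\chi)}.$$
Then $\vol_W(\xi)=\deg(\ph|_W)\vol_W(\xi M)$. Take $W=V(\fp)$. A maximal chain of primes below $\fp$ gives homogeneous elements $x_i$ with $\vol_W(\xi)/\vol_Z(\xi)\leq\prod\xi(\deg x_i)$. If $d_\fp=d/\deg(\ph|_W)$ were one, this positive ratio would be constant along $\xi M^{-k}\to0$, which is absurd. If $J\notin\fp$, the iterates give quasi-\'etale covers of unbounded degree of the klt germ at $\fp$. This contradicts the finiteness of its regional fundamental group \cite{Bra21}.
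\end{proof}

\begin{lemma}\label{lem: test}
Let $j$ divide $J$, and let $\fa\neq0$ be an ideal with $\Tr(\fa/j)\subseteq\fa$. Then every minimal prime $\fp$ of $\fa$ is totally periodic, and $j_{(k)}\notin\fp$ for all $k$.
\end{lemma}

\begin{proof}
Suppose that a prime $\fp'$ over $\fp$ does not contain $\fa$. Choose $x\in\fa$ in all other primes over $\fp$, whose residue at $\fp'$ has nonzero trace. Then $\Tr x\in\fa\setminus\fp$, a contradiction. Thus $\ph^{-1}V(\fa)\subseteq V(\fa)$, and the first assertion follows. If $j_{(k)}\in\fp$ for some $k$, then $j_{(l)}$ lies in any given power of $\fp$ for $l\gg0$, and hence in $\fa R_\fp$. Taking $l$ divisible by the period gives $d^l=\Tr_l(j_{(l)}/j_{(l)})\in\fa R_\fp$, a contradiction.
\end{proof}

\begin{lemma}\label{lem: face}
Let $Z$ be admissible, and let $S\subseteq R$ be the sum of the $R_\chi$ over an $M$-stable face of the cone of degrees. Then $\Spec S$ is admissible, and the geometric generic fiber of $Z\to\Spec S$ is a klt cone. The Jacobian $J_S$ of $\ph|_S$ divides $J$, and no prime factor of $J/J_S$ lies in $S$.
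\end{lemma}

\begin{proof}
Every factor of a nonzero element of $S$ lies in $S$. Hence $S$ is factorial, its primes stay prime in $R$, and no divisor of $Z$ maps into codimension two. The fibers are connected, because a one-parameter subgroup contracts them. So the geometric generic fiber is integral, and a connected quasi-\'etale cover of $\Spec S$ pulls back to one of $Z$. As a direct summand of $R$, the ring $S$ has rational singularities. Being factorial, it is klt. Finally, a prime of $S$ has the same ramification index for $\ph$ and for $\ph|_S$.
\end{proof}

\subsection{Valuations}

A nontrivial valuation $v$ is \emph{totally invariant} if, for some integer $q>1$, it is the only valuation $v'$ with $\ph_*v'=qv$. Divisorial valuations are normalized when we form Rees algebras.

\begin{lemma}\label{lem: rees}
\begin{enumerate}
\item Let $v$ be quasi-monomial and totally invariant under a finite endomorphism of a function field. Then so are all nearby valuations in the smallest rational cone of monomial valuations containing $v$.
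\item Let $Z$ be admissible and let $v$ be a totally invariant divisorial valuation over $Z$. Then $R^v=\bigoplus_{i\in\bZ}\{v\geq i\}s^{-i}$, with $\ph(s)=s^q$, defines an admissible cone $Z^v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v$ be monomial in $z_1,\dots,z_r$ with $\bQ$-independent weights, and let $\kappa$ be its residue field. The initial term of any given function is a single monomial, and is the same for nearby $v'$. That of $\ph(z_i)$ lies in $\kappa^*z_i^q$. Applying this also to generators of an affine chart gives $\ph_*v'=qv'$. The local degree at $v'$ is $q^r[\kappa:\ph(\kappa)]$, as at $v$. It is therefore the full degree.

(2) The log discrepancy of $v$ for $(Z,\Delta_k)$ is $a(v)/q^k<1$ for large $k$. Hence $R^v$ is finitely generated \cite{BCHM10}. The crepant pullback to $Z^v$ of the plt pair $(Z\times\bA^1,\Delta_k\times\bA^1+Z\times0)$ is effective and klt. Since $R^v/s=\gr_vR$ is a domain and $R^v[1/s]=R[s^{\pm1}]$, the ring $R^v$ is factorial. Also $Z^v_\reg$ is simply connected, because a loop around $\{s=0\}$ generates $\pi_1(Z_\reg\times\bC^*)$. Total invariance makes $\ph$ finite on $R^v$.
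\end{proof}

We use the following results on klt pairs. At a nonclosed point they are obtained by passing to the geometric generic transversal slice.

\begin{enumerate}[label=(V\arabic*),leftmargin=3em]
\item\label{V1} On a klt germ of dimension $h$, the normalized volume $a(v)^h\vol(v)$ has a minimizer, unique up to scaling. It is quasi-monomial, and the nearby rational points of its smallest rational cone are Koll\'ar components. The graded ring of a Koll\'ar component is klt. Under a crepant Galois cover, the minimizer restricts to the minimizer. See \cite{Blu18,LX18,Xu20,XZ21,XZ25}.
\item\label{V2} Let $u_1,u_2$ be nontrivial valuations of finite log discrepancy whose centers contain a subvariety $W$. There is a quasi-monomial valuation $w$, whose center contains $W$, such that $w\geq(u_1+u_2)/2$ on regular functions and $a(w)\leq(a(u_1)+a(u_2))/2$. Indeed, by \cite[Lemma~3.12]{XZ21}, the ideals $\sum_i\{u_1\geq i\}\cap\{u_2\geq m-i\}$ form a graded sequence with threshold at most $a(u_1)+a(u_2)$ at $W$. A quasi-monomial valuation computes this threshold \cite[Theorem~1.1]{Xu20}.
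\end{enumerate}

\section{Splitting off variables}\label{sec: split}

In this section $Z=\Spec R$ is admissible.

\subsection{Totally invariant divisors}

\begin{proposition}\label{prop: divisor}
Let $t$ be a homogeneous prime with $\ph(t)\in\bC^*t^q$, and put $D=\dv t$.
\begin{enumerate}
\item If $(Z,D)$ is plt, then $R\cong(R/t)[t]$.
\item Otherwise, an iterate of $\ph$ has a totally invariant divisorial valuation $v$ such that $\gr_vR\cong R$ as $\Lambda$-graded algebras, and $v$ is not a linear function of the degree.
\item In either case $R\cong R'[y]$ as $\Lambda$-graded algebras, where $\Spec R'$ is admissible for a grading refining the given one.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\Delta_k\geq(1-q^{-k})D$, the pair $(Z,D)$ is lc. Put $J'=J/t^{q-1}$. The log discrepancy $a_D$ of this pair satisfies $a_D(\ph_*u)=a_D(u)+u(J')$.

\medskip\noindent\textbf{Step 1.} We prove (1).

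The ideal $\fa=\{\delta t:\delta\in\Der R\}$ is not contained in $(t)$. Taking $c=1/J$ in \eqref{eq: trace} gives $\Tr(\fa/J')\subseteq\fa$. A minimal prime $\fp$ of $\fa$ is therefore totally periodic and contains no $J'_{(k)}$. By Lemma~\ref{lem: local degree} it contains some $J_{(k)}$, so $\fp\supsetneq(t)$. But $D$ is a klt Gorenstein cone with Jacobian $J'|_D$, up to a scalar. The same lemma, applied to $D$, puts some $J'_{(k)}$ in $\fp$. Hence $\fa=R$.

\medskip\noindent\textbf{Step 2.} Assuming that $(Z,D)$ is not plt, we construct $v$.

Every $u$ with $\ph_*u$ an lc place is an lc place with $u(J')=0$. After iteration, the finitely many lc centers are thus totally invariant and not contained in $\dv J'$. Let $\fp$ define a minimal lc center, of codimension $h\geq2$.

Let $E\subset Y$ be a Koll\'ar component of $(R_\fp,(1-\ep)D)$. For $\ep$ small in terms of $h$, the ACC for log canonical thresholds \cite{HMX14} shows that $(Y,E+D_Y)$ is lc. If $a_D(E)>0$, no lc place of $(Z,D)$ could have center $\fp$. So $a_D(E)=0$. By \ref{V1}, the minimizer $v_\ep$ for $(R_\fp,(1-\ep)D)$ is an lc place of $(Z,D)$. On such places the normalized volume is $\ep^ha(u)^h\vol(u)$. Hence $v_\ep$ is independent of $\ep$.

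At $\fp$, the map $\ph$ is crepant from $(Z,(1-q\ep)D)$ to $(Z,(1-\ep)D)$. Its Galois closure is quasi-\'etale over the source, by Abhyankar's lemma. Applying \ref{V1} at each point of this closure over $\fp$ shows that every extension of $v_\ep$ is proportional to $v_{q\ep}=v_\ep$. Evaluation at $t$ fixes the factor. Thus $v_\ep$ is totally invariant. Lemma~\ref{lem: rees}(1) gives a totally invariant Koll\'ar component $v$ at $\fp$. It is an lc place of $(Z,D)$, and in particular it is homogeneous.

\medskip\noindent\textbf{Step 3.} We show that $\gr_vR\cong R$.

The crepant pullback to $Z^v$ of the lc pair $(Z\times\bA^1,D\times\bA^1+Z\times0)$ is effective and contains $\dv s$. By minimality of $\fp$, every lc center of $(Z^v,\dv s)$ therefore dominates $V(\fp)\times0$. Over $\fp$, the divisor $\dv s=\Spec\gr_vR$ is klt. So $(Z^v,\dv s)$ is plt, and (1) gives $R^v\cong(\gr_vR)[s]$. Now set $s=1$.

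\medskip\noindent\textbf{Step 4.} We show that $v$ is not a linear function of the degree.

Suppose that it is. Let $S$ be the subring of weight zero, and let $F$ be the geometric generic fiber over $\Spec S$. It is an $h$-dimensional klt cone graded by $v$. Since $J'\in S$, the induced endomorphism of $F$ ramifies only along $D_F$. Let $(\widetilde F,\widetilde D)$ be the universal quasi-\'etale cover \cite{Bra21}.

We claim that $(\widetilde F,\widetilde D)$ is a toric pair. The map $\ph^k:F\to F$ is quasi-\'etale over the cyclic cover obtained by adjoining $t^{1/q^k}$. Hence $\widetilde F$ is also the universal cover of this cyclic cover, and $\widetilde F\to F\xrightarrow{\ph^k}F$ is Galois. Its group $G_k$ lies in the linear algebraic group of graded automorphisms of $(\widetilde F,\widetilde D)$. By Jordan's theorem, a subgroup of bounded index in $G_k$ lies in a maximal torus. If maximal tori had dimension less than $h$, this subgroup would fix a nonconstant ratio of homogeneous elements of a fixed degree. Some elementary symmetric function of its $G_k$-orbit would be nonconstant, of bounded degree, and in the image of $\ph^k$. This is impossible for large $k$. So $\widetilde F$ is toric and $\widetilde D$ is invariant. Since $a_D(v)=0$, it is the whole boundary.

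Put $K=\mathrm{Frac}\,R$. Let $\Gamma\cong\bZ^h$ be the group of units on $\widetilde F\setminus\widetilde D$ modulo constants. It is preserved by $\mathrm{Gal}(\overline K/K)$, which acts through a finite group, and by an extension of $\ph$ to $\overline K$. Let $\cE$ be the reflexive sheaf $\Omega_{Z/\Spec S}(\log D)$. The map $d\log$ sends a basis of $\Gamma$ to a basis of $\cE\otimes\overline K$. By Lemma~\ref{lem: face}, $J'/J_S$ is a unit, so $\ph^*\cE\to\cE$ is an isomorphism in codimension one.

For a prime divisor $B$, measure orders in $\cE$ at a place of $\overline K$ over $B$. Let $n_1(B)$ be the least order of an element of $d\log\Gamma$, and let $n_2(B)$ be the order of the wedge of a basis. The homogeneous $\bQ$-divisors $\sum_Bn_i(B)B$ are fixed by $\ph^*$. So are their positive and negative parts, which must vanish because $M$ fixes no nonzero degree. Thus $\Gamma$ injects into the fiber of $\cE$ at each such place, and inertia groups act trivially on $\Gamma$. Since $Z_\reg$ is simply connected, the whole Galois group acts trivially. It permutes the components of $\widetilde D$ transitively, because $D$ is prime. Each unit therefore has the same order along all of them, and $h\leq1$. This contradiction proves (2).

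\medskip\noindent\textbf{Step 5.} We prove (3).

In case (2), $\gr_vR$ with the endomorphism $\gr\ph$ is admissible and has larger rank. The prime factors of the initial form of $t$ are totally periodic. The rank is at most $\dim Z$, so after finitely many such replacements we are in case (1).
\end{proof}

\subsection{Faces of the cone of degrees}

\begin{proposition}\label{prop: face}
Suppose that no prime divisor of $Z$ is totally periodic. Let $S$ be as in Lemma~\ref{lem: face}, and suppose that $S=\bC[x_1,\dots,x_m]$ is polynomial, with the $x_i$ homogeneous. Then $R\cong R'[x_1,\dots,x_m]$, where $R'=R/(x_1,\dots,x_m)$ is admissible.
\end{proposition}

\begin{proof}
Let $\fa\neq0$ be the ideal of those $c\in R$ for which every $c\,\partial/\partial x_i:S\to R$ extends to a derivation of $R$. It suffices to show that $\fa=R$, since the variables can then be split off one at a time.

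Put $j=J/J_S$. For $c\in\fa$, Cramer's rule gives $\delta\in\Der R$ with $\delta(\ph x_l)=cJ_S\,\partial x_l/\partial x_i$ for all $l$. Then $\delta^{1/J}$ extends $\Tr(c/j)\,\partial/\partial x_i$. So Lemma~\ref{lem: test} applies to $\fa$ and $j$. By Lemma~\ref{lem: local degree}, each minimal prime of $\fa$ contains some $(J_S)_{(k)}$. Hence $\fb=\fa\cap S\neq0$.

Let $\mathcal L\subseteq\Der S$ consist of the derivations which extend to $R$, so that $\fb$ is the annihilator of $\Der S/\mathcal L$. Suppose that $\fb\neq S$, and let $\fp\supseteq\fb$ be a prime of least height $h$. Since $\mathcal L$ is closed under brackets, it preserves $\fb$, and hence $\fp$. By \eqref{eq: trace} with $c\in J_S^{-1}S$, it is stable under $\delta\mapsto\ell\circ\delta\circ\ph$ for every $\ell\in\mathrm{Hom}_S(\ph_*S,S)$. As $\ph_*S$ is free, it follows that $\mathcal L$ preserves the ideals $I_k=\ph^k(\fp)S$. Thus
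\begin{equation}\label{eq: jacobian ideal}
\fb\cdot\partial I_k\subseteq I_k\qquad\text{for all }\partial\in\Der S.
\end{equation}
No nonzero proper ideal of a localization of $S$ is stable under all derivations. So every prime over $\fp$ contains $\fb$, and $\fp$ is totally periodic. By hypothesis, $h\geq2$. After iteration we may assume that $\fp$ is totally invariant.

We now work in $\widehat S_\fp=\kappa[[y_1,\dots,y_h]]$. The ideal $I_k$ is a complete intersection of colength $d_\fp^k$. Let $I_k'$ be generated by $I_k$ and its partial derivatives, and let $b$ be the colength of $\fb$. By \eqref{eq: jacobian ideal} and Gorenstein duality, $I_k'/I_k$ has length at most $b$. Consider the finite set of monomials outside an initial ideal of $I_k$. On each line parallel to the $y_i$-axis, its last member lies in the initial ideal of $I_k'$. So its projections along $y_1$ and along $y_2$ have at most $b$ elements each. Therefore $d_\fp^k\leq b^2$ for all $k$, contrary to Lemma~\ref{lem: local degree}.
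\end{proof}

\section{Totally invariant valuations in rank one}\label{sec: val}

Let $Z$ be admissible of rank one and dimension $N=n+1\geq2$. Then $\ph$ multiplies degrees by an integer $q>1$, and $d=q^N$. It induces an endomorphism $f$ of $X=\Proj R$ with $f^*H\sim_\bQ qH$, where $H$ is the ample $\bQ$-divisor of degree one.

Let $\cV$ be the set of homogeneous valuations on $Z$ whose center is not the vertex. We identify it with the set of valuations on $X$. Then $a$ is the log discrepancy of the klt pair $(X,\Delta_X)$, where $\Delta_X$ is the orbifold divisor of the grading. The function $a$ is lower semicontinuous, and its sublevel sets are compact \cite{JM12}. Put $\psi=q^{-1}\ph_*$, and call $u'$ a \emph{$k$-preimage} of $u$ if $\psi^ku'=u$. Define
$$\|u\|=\sup_x\frac{u(x)}{\deg x},\qquad\theta_k=\sup_{0<a(u)<\infty}\frac{\|\psi^ku\|}{a(u)}.$$
Izumi's inequality gives $\theta_0<\infty$. Since $\|\psi u\|\leq\|u\|$, the sequence $\theta_k$ decreases to a limit $\theta(\ph)\geq0$.

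\begin{proposition}\label{prop: valuation}
If $\theta(\ph)>0$, then an iterate of $\ph$ has a totally invariant divisorial valuation in $\cV$.
\end{proposition}

For a linearly bounded multiplicative filtration $\cF$ of $R$, viewed as a function on homogeneous elements, take the least mean of $e^{-\cF(s_i)/m}$ over the bases $(s_i)$ of $R_m$. Bases compatible with $\cF$ attain it. Let $\Phi(\cF)$ be its limit for divisible $m\to\infty$, which exists by \cite{BC11}.

Let $\cF$ be the minimum of the $k$-preimages of $u$. For $t<\|u\|$, the algebra $\bigoplus_m\cF^{\geq tm}R_m$ is the integral closure in $R$ of the image under $\ph^k$ of the corresponding algebra for $u$. The two algebras have the same volume, because $d^k=q^{kN}$. Hence
\begin{equation}\label{eq: phi}
\Phi(u')\leq\Phi(\cF)=\Phi(u)\qquad\text{for every $k$-preimage }u'\text{ of }u.
\end{equation}

\begin{lemma}\label{lem: gap}
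Given $C,\eta>0$, there is $\delta>0$ with the following property. Suppose that $\|u_1\|,\|u_2\|\leq C$, and that $u_1(x)\geq u_2(x)+\eta\deg x$ for some $x$ of positive degree. Then $\Phi(\min(u_1,u_2))\geq\Phi(u_1)+\delta$, and every $w\geq(u_1+u_2)/2$ satisfies $\Phi(w)\leq(\Phi(u_1)+\Phi(u_2))/2-\delta$.
\end{lemma}

\begin{proof}
Choose $\kappa>0$ with $\kappa(C+\eta)<\eta/2$. Consider $x^iR_{m-i\deg x}\subseteq R_m$, where $i\deg x=(1-\kappa)m+O(1)$. On this subspace, the least value of $u_1$ exceeds the largest finite value of $u_2$ by at least $\eta m/2$. So in a basis of $R_m$ compatible with both valuations, a proportion of at least $\kappa^n+o(1)$ of the vectors satisfies $u_1-u_2\geq\eta m/2$. Both assertions follow by computing in this basis, since $e^{-t}$ is strictly decreasing and strictly convex.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: valuation}]
Let $a_k(u)$ be the largest log discrepancy of a $k$-preimage of $u$. If $b_i$ are the coefficients of the characteristic polynomial of $J_{(k)}$ under $\ph^k$, then \eqref{eq: discrepancy} gives
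\begin{equation}\label{eq: ak}
a_k(u)=q^k\bigl(a(u)-\min_iu(b_i)/i\bigr).
\end{equation}

\noindent\textbf{Step 1.} For some $C$, the set $\cS=\{u:a_k(u)\leq C\text{ for all }k\geq0\}$ contains a nontrivial valuation.

Fix $j$ and take $k\gg j$. Choose $u_0$ with $a(u_0)=1$ and $\|\psi^ku_0\|\geq\theta(\ph)/2$, and put $u_i=\psi^iu_0$. For $i\leq k$ we have $\theta(\ph)/2\leq\|u_i\|\leq\theta_0$. By \eqref{eq: discrepancy}, $a(u_i)\leq C_0$ with $C_0$ independent of $j$ and $k$.

The numbers $\Phi(u_i)\in[0,1]$ increase with $i$. So $\Phi(u_i)-\Phi(u_{i-j})\leq2j/k$ for some $i$. Let $u'$ be an $l$-preimage of $u_i$, with $l\leq j$. Then $\|u'\|\leq\theta_0q^jC_0$. For $k$ large, \eqref{eq: phi} and Lemma~\ref{lem: gap} give $u'(J_{(l)})\geq u_{i-l}(J_{(l)})-1$. By \eqref{eq: discrepancy}, $a(u')\leq a(u_{i-l})+1\leq C:=C_0+1$.

A limit point of these valuations $u_i$, as $j\to\infty$, lies in $\cS$. Since $a(u_i)\geq\theta(\ph)/2\theta_0$, the continuous function $q^la-a_l$ is at least one on them for a fixed large $l$. So the limit is nontrivial.

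\medskip\noindent\textbf{Step 2.} Some nontrivial $u\in\cS$ has a totally periodic center.

The set $\cS$ is stable under taking preimages. Let $W\subset X$ be the center of a nontrivial $u\in\cS$, of codimension $h$. Each component $W'$ of $W_k=f^{-k}(W)$ is the center of a $k$-preimage $u'$. We have $a(u')\leq C$, so the local volume of $u'$ is bounded below independently of $k$. To see the uniformity, project $X$ finitely to $\bP^n$ and use Izumi's inequality there. Since $u'((f^k)^*I_W)=q^ku(I_W)$, the multiplicity $e_{W'}$ of $(f^k)^*I_W$ along $W'$ is at least $cq^{kh}$. On the other hand, $\sum e_{W'}\deg W'=O(q^{kh})$. Thus $\deg W_k$ is bounded.

After replacing $u$ by a preimage, all $W_k$ are irreducible. Suppose that they are distinct, and let $\Sigma$ be the closure of $\bigcup_{j\geq k}W_j$ for $k\gg0$. Then $f(\Sigma)=\Sigma$, and all components of $\Sigma$ have dimension greater than $\dim W$. For each $l$, the map $f^l|_\Sigma$ is \'etale over the generic point of some $W_j$. This gives $\deg W_{j+l}\geq c'q^l$, a contradiction.

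\medskip\noindent\textbf{Step 3.} We minimize $\Phi$.

Pass to an iterate with $f^{-1}(W)=W$. The set $\mathcal K$ of those $u\in\cS$ whose center contains $W$ is closed and stable under preimages. By \eqref{eq: ak}, it is also stable under the operation $(u_1,u_2)\mapsto w$ of \ref{V2}. Lemma~\ref{lem: gap} shows that every minimizing sequence for $\Phi$ on $\mathcal K$ is Cauchy for the distance $\sup_x|u_1(x)-u_2(x)|/\deg x$. So $\Phi$ has a unique minimizer $v\in\mathcal K$. It is nontrivial, because $\Phi(v)<1$.

By \eqref{eq: phi}, every preimage of $v$ equals $v$. Applying \ref{V2} with $u_1=u_2=v$ gives a quasi-monomial minimizer, so $v$ is quasi-monomial. Lemma~\ref{lem: rees}(1), applied on $X$, completes the proof.
\end{proof}

\section{Symmetric tensors and polynomial cones}\label{sec: tensors}

For a cone $Z$ of rank one, put $\cA(Z)=\cO(T^*Z_\reg)$. This is the algebra of symmetric tensors. It is graded by \emph{order} along the fibers and by \emph{degree}, so that $\partial/\partial x$ has order one and degree $-\deg x$. The symplectic form $\omega$ has order one and degree zero. The \emph{null cone} $\cN(Z)\subseteq T^*Z_\reg$ is the common zero set of the tensors of negative degree.

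\subsection{A symplectic criterion}

\begin{proposition}\label{prop: symplectic}
Let $Z$ be a cone of rank one and dimension $N$. Assume the following.
\begin{enumerate}
\item The algebra $\cA(Z)$ is finitely generated, and $\omega^N$ is regular on a resolution of $Y=\Spec\cA(Z)$.
\item Over a big open subcone $U\subseteq Z_\reg$, the null cone is the zero section.
\end{enumerate}
Then there is a graded finite quasi-\'etale cover $\bA^N\to Z$.
\end{proposition}

\begin{proof}
The open set $T^*Z_\reg$ is big in $Y$. So $Y$ has rational Gorenstein singularities, and it is a symplectic variety \cite{Nam01}. Choose bihomogeneous generators of $\cA(Z)$. For $0\neq\alpha\in T^*U$, take the largest value of $-\deg\rho/\ord\rho$ over the generators $\rho$ of positive order with $\rho(\alpha)\neq0$. Let $\tau>0$ be the least of these numbers, and fix $\alpha$ attaining it. After rescaling degrees, let $\lambda$ be the $\bC^*$-action with weights $\deg+\tau\ord$. Then $\omega$ has weight $\tau$. All functions of negative weight vanish at $\alpha$, so $p=\lim_{t\to0}\lambda(t)\alpha$ exists.

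We record one consequence of the choice of $\tau$. Let $\beta\neq0$ be a homogeneous section of the pullback of $\Omega_U$ to a finite graded cover. Some generator $\rho$ of positive order and weight at most zero has $\rho(\beta)\neq0$, and this function has nonnegative degree. Hence
\begin{equation}\label{eq: forms}
\deg\beta\geq\tau,\quad\text{and if $\deg\beta=\tau$, then $\rho(\beta)$ is a nonzero constant.}
\end{equation}

\noindent\textbf{Step 1.} The set $L=\{y:\lim_{t\to0}\lambda(t)y=p\}$ has dimension at least $N$ at $\alpha$.

Let $Y^-$ be the set of points having a limit as $t\to\infty$. By \cite{Kal06}, $Y$ has finitely many symplectic leaves, and the normalized closure of each is a symplectic variety. On an equivariant resolution, a regular form of positive weight restricts to zero on every repelling Bia{\l}ynicki-Birula cell. Thus $Y^-$ is isotropic in each leaf, and $\dim Y^-\leq N$.

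Take the closure of $\{(\lambda(t)y,y,t):t\neq0\}$ in $Y\times Y\times\bA^1$. Its fiber at $t=0$ has pure dimension $2N$ and contains $(p,\alpha)$. The first projection maps this fiber into $Y^-$, and the preimage of $p$ lies in $\{p\}\times L$. The claim follows.

\medskip\noindent\textbf{Step 2.} We split off a variable on a quasi-\'etale cover.

The generators of positive order and weight at most zero are constant on $L$, and their only common zeros in $T^*U$ form the zero section. So $L\cap T^*U$ is finite over $U$. By Step~1, it has a component dominating $U$ and containing $\alpha$. On the Galois closure of this component we obtain a tautological section $\sigma\neq0$ of the pullback of $\Omega_U$, of degree $\tau$.

If a deck transformation $s$ fixes a point, then $\sigma-s^*\sigma$ vanishes there, so it is zero by \eqref{eq: forms}. The same holds for all conjugates of $\sigma$, so $s=1$. The cover is therefore \'etale over $U$. Conditions (1) and (2) pass to it, and we replace $Z$ by this cover.

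Choose $\rho$ of order $k$ with $\rho(\sigma)=1$. The derivation $\delta=\rho(\sigma^{k-1},\cdot)$ has degree $-\tau$ and satisfies $\sigma(\delta)=1$. The form $\iota_\delta d\sigma$ has degree zero, so it vanishes by \eqref{eq: forms}. Let $\xi$ be the Euler field and put $x=\sigma(\xi)/\tau$. Evaluating $\tau\sigma=\tau\,dx+\iota_\xi d\sigma$ on $\delta$ gives $\delta x=1$. Hence $Z=Z_1\times\bA^1$, and $\cA(Z)$ is a polynomial ring in two variables over $\cA(Z_1)$. Both conditions pass to $Z_1$, and we conclude by induction.
\end{proof}

\subsection{Tensors of negative degree}

We return to the notation of Section~\ref{sec: val} and assume that $\theta(\ph)=0$. Then
\begin{equation}\label{eq: small}
u(\ph^jx)=o(q^j)\qquad\text{for every divisorial }u\in\cV\text{ and every }x\neq0.
\end{equation}
The weighted mean of $u'(c)$ over the $k$-preimages of $u$ is at most $\|u\|\deg c$, and $\|u\|\leq\theta_ka(u')$. So, for fixed $c\neq0$ and all large $k$,
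\begin{equation}\label{eq: good preimage}
\text{every divisorial $u\in\cV$ has a $k$-preimage $u'$ with }u'(c)<a(u').
\end{equation}

Fix a finite set of prime divisors containing the components of $\dv J$. We will enlarge it when needed. A prime divisor is \emph{general} if it is not in the forward orbit of this set. Preimages of general divisors are general. Only finitely many iterated preimages of a given divisor fail to be general, and by \eqref{eq: small} there are infinitely many iterated preimages.

For a prime divisor $B$, the least ramification index of $\ph^k$ over $B$ is thus nondecreasing and bounded in $k$. Let $m(B)$ be its limit. For large $k$, the coefficient of $B$ in $\Delta_k$ is at least $1-1/m(B)$. Since $\deg\Delta_k$ is bounded, $m(B)=1$ for all but finitely many $B$. Let $\widetilde Z\to Z$ be the normal Galois cover obtained by adjoining an $m(B)$-th root of the equation of each $B$.

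For a bihomogeneous $\sigma\in\cA(Z)$, the function $\alpha\mapsto\sigma((\ph^k)^*\alpha)$ is multivalued on $T^*Z_\reg$. We call the coefficients of its characteristic polynomial the \emph{$k$-norms} of $\sigma$. They belong to $\cA(Z)$, and their ratio of degree to order is that of $\sigma$ divided by $q^k$.

Let $\ph^k(Q)=B$, with ramification index $e$. In transverse coordinates, $B$ is given by $z^e=\tilde z^{\,m(B)}$, where $z$ and $\tilde z$ are coordinates on the source and on $\widetilde Z$. Thus
\begin{equation}\label{eq: local}
d\tilde z=\tfrac{e}{m(B)}\,z^{e/m(B)-1}dz.
\end{equation}
For large $k$ we always have $e\geq m(B)$, which gives the following facts.
\begin{enumerate}[label=(N\arabic*),leftmargin=3em]
\item\label{N1} All $k$-norms belong to $\cA(\widetilde Z)$.
\item\label{N2} Suppose that some tensors have no common nonzero zero over the generic point of $Q$. Then the common zeros of their $k$-norms, over the generic points of $\widetilde Z$ above $B$, are multiples of $d\tilde z$. If $e=m(B)$, only the zero covector remains.
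\end{enumerate}
We can apply this to generators of $\Der R$. Therefore, over any given prime divisor of $\widetilde Z$, tensors in $\cA(Z)\cap\cA(\widetilde Z)$ with $\deg\leq\ep\ord$ have no common nonzero zero at the generic point, for every $\ep>0$.

Call a general divisor $Q$ \emph{critical} if some iterate ramifies along it. The kernel of the differential is then a line $\kappa_Q$, independent of the iterate. For some $l$,
\begin{equation}\label{eq: gain}
\text{the ramification index of $\ph^l$ along $Q$ exceeds }m(\ph^lQ).
\end{equation}
Indeed, if the orbit of $Q$ is infinite or ends in an unramified cycle, then eventually $m(\ph^lQ)=1$. Otherwise the ramification index is unbounded.

\begin{proposition}\label{prop: generic}
The null cone $\cN(Z)$ is the zero section over a dense open set.
\end{proposition}

\begin{proof}
Suppose not. The generic fiber of $\cN(Z)$ defines a nonempty reduced subscheme $\cN_\eta$ of a projective $n$-space over $\bC(X)$.

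\medskip\noindent\textbf{Step 1.} We pass to a cover on which the components of $\cN_\eta$ are defined.

Norms of tensors of negative degree have negative degree. So $\ph^*\cN_\eta\subseteq\cN_\eta$, and equality holds because the Hilbert polynomials agree. Let $X'\to X$ be the smallest Galois cover over which the geometric components of $\cN_\eta$ are defined. Let $G$ be its group and $Z'\to Z$ the corresponding cover. Then $f$ lifts to $f':X'\to X'$. After iteration, $f'$ preserves every component. Since $Z_\reg$ is simply connected, $G$ is generated by the divisorial inertia groups of $Z'\to Z$.

Let $\Delta'$ be the branch boundary of $Z'\to Z$. Since $\ph$ lifts, $\ph_*$ does not decrease log discrepancies for $(Z,\Delta')$. By \eqref{eq: good preimage}, this pair is klt away from the vertex. Hence $X'$ is of klt type.

Let $X''$ be a small $\bQ$-factorialization of $X'$. The operator $q^{-1}f'^*$ on $N^1(X'')$ preserves the pseudoeffective cone and fixes its interior point $H$. So its powers accumulate at the identity. By \eqref{eq: small}, every effective divisor is then a numerical limit of effective $\bQ$-divisors whose order along any given divisorial valuation tends to zero. It is therefore nef \cite[Chapter~III]{Nak04}. In particular $H$ is ample on $X''$. Thus $X'$ is $\bQ$-factorial, and all its effective divisors are nef.

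Fix a geometric component of $\cN_\eta$, with projective model $\pi:\cC\to X'$ of dimension $s$. Let $\cE$ be its linear span, a saturated subsheaf of the pullback of $\Omega_Z$. Enlarge the finite set so that, over general divisors, the covers and the grading have no inertia, all components have geometrically integral fibers, and taking spans and their sums commutes with restriction. Let $\cG$ be the set of prime divisors $Q'\subset X'$ lying over a critical divisor $Q$ such that $\cE|_{Q'}$ does not annihilate $\kappa_Q$.

\medskip\noindent\textbf{Step 2.} There is a nonzero $\gamma\in\overline{\mathrm{NE}}(X')$ with $\gamma\cdot Q'=0$ for all $Q'\in\cG$.

Let $\mathcal P\to X$ be a smooth projective model of the bundle of lines in $T^*Z_\reg$ modulo the grading. By \cite[Lemma~III.5.10]{Nak04}, there is a $\bQ$-divisor $\zeta$ on $\mathcal P$ such that, for divisible $k$ and $j$, the sections of $k\zeta+jH$ are the tensors of order $k$ and degree $j$. As $\zeta$ is ample on the generic fiber, $\cN_\eta$ is the generic fiber of the augmented base locus $\mathbf B_+(\zeta)$. So $\cC$ is generically finite over a component $V$ of $\mathbf B_+(\zeta)$.

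For rational $\ep>0$, let $\cM_\ep$ consist of the moving parts of the pullbacks to $\cC$ of the systems $|k(\zeta+\ep H)|$, divided by $k$. This is a directed family of nef divisors on models of $\cC$. Put
$$b_i=\lim_{\ep\to0}\ \sup_{M\in\cM_\ep}M^i\cdot H^{s-i}.$$
The systems are free on the generic fiber, so $b_{s-n}>0$. Restricted volumes along a component of $\mathbf B_+(\zeta)$ tend to zero at $\zeta$, and they are computed by moving parts \cite[Theorems~5.7 and~2.13]{ELMNP09}. If $V=\mathcal P$, this is the continuity of the volume. Hence $b_s=0$. Choose $\nu$ with $b_\nu>0=b_{\nu+1}$.

Fix a nef and big class $L$ on $\cC$ and a number $\eta>0$. We write $\leq$ for the pseudoeffective order. The numbers $\sup_{\cM_\ep}(M+L)^s$ converge as $\ep\to0$. By Diskant's inequality \cite{BFJ09}, if nef and big classes $\beta_1\leq\beta_2$ have nearly equal volumes, then $\beta_1\geq t\beta_2$ with $t$ close to one. So there is $\ep_0\leq1$ with this property: for all $M_0\in\cM_{\ep_0}$ and $\ep<\ep_0$, some $M\in\cM_\ep$ satisfies $M_0\leq M+\eta L$. Fix $M_0$, on a smooth model $\cC_0$, such that $\gamma_0=M_0^\nu H^{s-\nu-1}$ satisfies $\gamma_0\cdot H\geq b_\nu/2$.

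Let $Q'\in\cG$ lie over $Q$. Take $l$ as in \eqref{eq: gain}, with ramification index $e$, and put $c_0=e/m(\ph^lQ)-1>0$. Fix $j$, and put $i=j+l$. Let $\hat f$ be the rational self-map of $\cC$ which sends $(y,\ph^*\alpha)$ to $(f'(y),\alpha)$. Given $\ep$ and $M$ as above, choose $M'\in\cM_{\ep/q^i}$ sufficiently divisible and put $\Pi=(\hat f^i)^*M'$. The sections defining $M$ are integral over their $i$-norms. Hence
$$\Pi\sim_\bQ M+E,\qquad E\geq0.$$

Consider the prime divisor of $\cC$ over a component of $f'^{-j}(Q')$. At its generic point the tautological covector does not annihilate the kernel of $d\ph^i$, because $Q'\in\cG$. By \eqref{eq: local}, its image $\alpha$ has a pole of order $c_0$ in the direction $d\tilde z$. By \ref{N2}, some section defining $M'$ is regular on $T^*\widetilde Z_\reg$ and nonzero on $d\tilde z$. The sections defining $M$ have no pole here. So $E$ has coefficient at least $c_0$ along this divisor.

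The other components of $\pi^*(f'^j)^*Q'$ on $\cC_0$ belong to a fixed finite set. Their coefficients are $o(q^j)$ by \eqref{eq: small}. Consequently, with an error term independent of $\ep$,
$$\Pi\cdot\gamma_0\geq c_0\,\pi_*\gamma_0\cdot(f'^j)^*Q'-o(q^j).$$

In the other direction, pulling back a tensor of order $k$ by $\ph^i$ creates poles bounded by $J_{(i)}^k$. So $\Pi\cdot L^{s-1}\leq Cq^i$. Using $M_0\leq M+\eta L$ and $M\leq\Pi$, we get
$$\Pi\cdot\gamma_0\leq\Pi^{\nu+1}H^{s-\nu-1}+C'\eta q^i.$$
For fixed $i$, the first term is a constant multiple of $M'^{\nu+1}H^{s-\nu-1}$, so it tends to zero with $\ep$. Now let $j\to\infty$ along a sequence for which $(q^{-1}f'^*)^j$ tends to the identity. We obtain $\pi_*\gamma_0\cdot Q'\leq C'\eta q^l/c_0$. Any limit of the classes $\pi_*\gamma_0$ as $\eta\to0$ is the required $\gamma$.

\medskip\noindent\textbf{Step 3.} The set $\cG$ is empty.

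Otherwise, let $\Theta$ be a finite sum of members of $\cG$ whose classes span those of all members. We may take $\Theta$ invariant under the stabilizer of $\cE$ in $G$. It is nef, and by Step~2 its numerical dimension $\mu$ is less than $n$. Replace $\gamma$ by $\Theta^\mu H^{n-\mu-1}$, which is again orthogonal to $\cG$. Let $g$ generate an inertia group of $Z'\to Z$, and let $D\subset X'$ be the divisor that it fixes pointwise. We claim that $g$ fixes $\gamma$.

Suppose first that $\gamma\cdot D=0$. Let $i\geq1$ be least with $\Theta^i\cdot D\cdot H^{n-i-1}=0$. By the Hodge index theorem for the form $\Theta^{i-1}H^{n-i-1}$, the classes $\Theta$ and $D$ are positively proportional modulo its kernel. So $i=\mu$, and $\gamma$ is proportional to $\Theta^{\mu-1}H^{n-\mu-1}\cdot D$. This class is represented by a cycle on $D$, so $g$ fixes it.

Suppose next that $\gamma\cdot D>0$. Then $\gamma\cdot(f'^j)^*D\geq cq^j$ for infinitely many $j$. By \eqref{eq: small}, infinitely many general preimages $Q'$ of $D$ have $\gamma\cdot Q'>0$. They lie over critical divisors, because $Z'\to Z$ ramifies along $D$ and not along $Q'$. They are not in $\cG$, so $\cE|_{Q'}$ annihilates $\kappa_Q$. Near a general point of $Q'$, a local deck transformation $\varrho$ of $\ph^j$ satisfies $f'^j\varrho=gf'^j$. Hence $\varrho^*\cE=g^*\cE$. Along $Q'$, the map $\varrho$ acts trivially on the annihilator of $\kappa_Q$. Thus $g^*\cE$ and $\cE$ agree along infinitely many divisors, and are equal. So $g$ fixes $\Theta$ and $\gamma$.

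The class $\gamma$ is therefore $G$-invariant. The sum of the conjugates of $\Theta$ is a positive multiple of $H$, because $R$ is factorial. This contradicts $\gamma\cdot\Theta=0$.

\medskip\noindent\textbf{Step 4.} We reach a contradiction.

Let $\cE_0\subseteq\Omega^{[1]}_Z$ be the saturated span of all of $\cN_\eta$. Its determinant is generated by a homogeneous reflexive form $\beta$, and $\ph^*\beta=b\beta$ with $b\in R$. By Step~3, $\cE_0|_Q$ annihilates $\kappa_Q$ for every critical $Q$. The local deck group of $\ph^k$ preserves $\cE_0$ and acts trivially on $\cE_0|_Q$. So $\cE_0$ is generated near $Q$ by invariant forms, and these are pullbacks of sections of $\cE_0$.

Hence no $b_{(k)}$ vanishes along a general divisor. Since every divisor has a general preimage, $b$ is constant. Then $\deg\beta=0$. Pulling back by the action $\bA^1\times Z\to Z$ and restricting to $0\times Z$, which is legitimate on klt spaces \cite{Keb13}, gives $\beta=0$.
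\end{proof}

\begin{proposition}\label{prop: theta zero}
If $\theta(\ph)=0$, then $R$ is a polynomial ring.
\end{proposition}

\begin{proof}
We verify the conditions of Proposition~\ref{prop: symplectic} for $\widetilde Z$. By Proposition~\ref{prop: generic}, there are finitely many tensors $\sigma_j$ of negative degree with no common nonzero zero over the generic point. Choose independent homogeneous derivations $\delta_1,\dots,\delta_N$ which are integral over $R[\sigma_j]$, and put $c=\omega_0(\delta_1,\dots,\delta_N)$. Fix $k$ so large that \eqref{eq: good preimage} and \ref{N1} hold.

\medskip\noindent\textbf{Step 1.} We verify condition (1).

Let $\cA_1\subseteq\cA(\widetilde Z)$ be generated by the functions and derivations of $\widetilde Z$ and the $k$-norms of the $\sigma_j$. Let $Y_1$ be an equivariant resolution of $\Spec\cA_1$, in which the complement $\Sigma$ of $T^*\widetilde Z_\reg$ is a simple normal crossing divisor. We claim that $\omega^N$ is regular on $Y_1$.

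Let $v$ be the valuation of a component of $\Sigma$, and let $a_\omega(v)$ be its log discrepancy with respect to $\omega^N$. This quantity is unchanged under finite field extensions. It is also unchanged when we subtract a multiple of the degree from $v$, because $\deg\omega=0$. Subtract the nonnegative multiple for which $u=v|_R$ lies in $\cV$. The values of $v$ on the norms of the $\sigma_j$ can only increase.

Extend $v$ through the map on cotangent bundles induced by $\ph^k$. By \eqref{eq: good preimage}, we can choose the extension $v'$ so that $u'=v'|_R$ is trivial or satisfies $u'(c)<a(u')$. The $\sigma_j$ are integral over their norms, so $v'(\delta_i)\geq0$. Thus $v'$ is a nontrivial valuation centered on $Z\times\bA^N$, with coordinates $\delta_i$. There $\omega^N$ is a constant multiple of $c^{-1}\omega_0\wedge d\delta_1\wedge\dots\wedge d\delta_N$. Therefore
$$a_\omega(v)=a_{Z\times\bA^N}(v')-u'(c)>0,$$
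which proves the claim.

Now $K_{Y_1}=\dv\omega^N$ is effective and supported on $\Sigma$. Hence $\cA(\widetilde Z)=\cO(Y_1\setminus\Sigma)$ is a quotient of the log canonical ring of $(Y_1,\frac12\Sigma)$ over $\cA_1$. That ring is finitely generated \cite{BCHM10}. Every valuation centered on $\Spec\cA(\widetilde Z)$ has a center on $Y_1$, so (1) holds.

\medskip\noindent\textbf{Step 2.} We verify condition (2).

Let $B$ be a prime divisor. Apply \ref{N2} to the $\sigma_j$ and to a sufficiently general preimage of $B$. It follows that, near the generic point of a divisor $\{\tilde z=0\}$ over $B$, the nonzero points of $\cN(\widetilde Z)$ lie in the conormal bundle of this divisor.

Suppose that the conormal bundle does lie in $\cN(\widetilde Z)$. For each $\ep>0$, some tensor of positive order with $\deg\leq\ep\ord$ is nonzero on $d\tilde z$. By finite generation, some tensor $\rho$ of positive order and degree zero is nonzero there. The Hamiltonian field of $\rho$ preserves the ideal generated by the tensors of negative degree, so it is tangent to $\cN(\widetilde Z)$. But $\{\rho,\tilde z\}=\pm\ord(\rho)\,\rho\neq0$ at $d\tilde z$. This contradiction proves (2).

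\medskip\noindent\textbf{Step 3.} We conclude.

The resulting map $\bA^N\to\widetilde Z$ is the universal quasi-\'etale cover, so it is Galois over $Z$. Its group over $Z$ preserves a positive grading and can be linearized. It is generated by reflections, because $Z_\reg$ is simply connected. The Chevalley--Shephard--Todd theorem shows that $R$ is polynomial.
\end{proof}

\subsection{Admissible cones are affine spaces}

A \emph{coordinate subring} of a graded polynomial ring is a subring generated by some, but not all, members of a system of homogeneous variables.

\begin{theorem}\label{thm: cone}
The ring $R$ of an admissible cone is polynomial. If the cone has rank one and dimension at least two, and $\theta(\ph)>0$, then an iterate of $\ph$ preserves a coordinate subring.
\end{theorem}

\begin{proof}
We use induction on $N=\dim R$, the case $N\leq1$ being clear. If some prime divisor is totally periodic, apply Proposition~\ref{prop: divisor}(3). If there is none and the rank is at least two, apply Lemma~\ref{lem: face} and Proposition~\ref{prop: face} to an extremal ray. In rank one with $\theta(\ph)=0$, apply Proposition~\ref{prop: theta zero}.

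In the remaining case take $v$ from Proposition~\ref{prop: valuation}. The cone $Z^v$ is admissible of rank two, and $s$ is totally invariant. So $R^v\cong R'[y]$, with $R'$ admissible of dimension $N$. Suppose that $R'$ has rank one. Then the homogeneous prime $s$ is a scalar multiple of $y$ or lies in $R'$. In the first case $R'\cong\gr_vR$, which has rank two. In the second, $R'\subseteq\bC[s]$, which is impossible. So $R'$ has rank at least two, and it is polynomial by the cases already treated. Then $R[s^{\pm1}]=R^v[1/s]$ is regular. Thus $R$ is regular and positively graded, hence polynomial.

For the last assertion, we find a valuation $w$, not proportional to the degree, such that $\gr_wR$ is polynomial and $\ph_*w=qw$ after iteration. If $(Z^v,\dv s)$ is plt, take $w=v$. Otherwise, Proposition~\ref{prop: divisor}(2) gives a valuation $v^+$ of $R^v$ with $\gr_{v^+}R^v$ polynomial, and we take $w=v^+|_R$. It is not proportional to the degree, since $v^+$ is not linear in the bidegree. Moreover, $(\gr_wR)[s^{\pm1}]$ is a localization of $\gr_{v^+}R^v$, so $\gr_wR$ is polynomial.

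Thus $w$ is monomial in suitable homogeneous variables. The homogeneous elements which maximize $w(x)/\deg x$ generate the required subring.
\end{proof}

\section{Polynomial bundles over abelian varieties}\label{sec: bundles}

Let $g$ be an int-amplified isogeny of an abelian variety $A$. We use the following fact from \cite[Lemma~4.1]{Meng20} and \cite[Lemma~2.12]{JL26}:
\begin{equation}\label{eq: open}
\text{a nonempty open set $U\subseteq A$ with $g(U)\subseteq U$ equals $A$.}
\end{equation}

A \emph{polynomial bundle} is a graded $\cO_A$-algebra $\cR$ which is \'etale locally the constant family with fiber a polynomial cone. It is \emph{split} if it is the symmetric algebra of a direct sum of homogeneous line bundles. An \emph{expanding endomorphism} of $\cR$ is a multiplicative family of maps $\ph:g^*\cR_\chi\to\cR_{M\chi}\otimes L_\chi$ which is finite on fibers. Here $M$ is as before, and the line bundles $L_\chi$ are multiplicative in $\chi$. These data can be pulled back by the multiplication maps $[m]$, which commute with $g$.

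\begin{proposition}\label{prop: bundle}
A polynomial bundle with an expanding endomorphism becomes split after pullback by some $[m]$.
\end{proposition}

\begin{proof}
We use induction on the number of variables, which we may assume to be at least two. We freely iterate $\ph$ and pull back by multiplication maps.

\medskip\noindent\textbf{Step 1.} We treat the case where $\ph$ preserves a bundle $\cS\subset\cR$ of coordinate subrings.

Let $\fn\subset\cS$ be the ideal of nonzero degrees, and put $\cB=\cR/\fn\cR$. By induction, $\cS$ and $\cB$ are split. Let $y_i$ be the variables of $\cB$, given by line bundles, and let $\bar\ph$ be its endomorphism. We first show that the bundle map
\begin{equation}\label{eq: injection}
\Der_{\cO_A}\cB\ni\delta\longmapsto(\delta(\bar\ph y_i))_i
\end{equation}
has a retraction in each degree.

Let $\mathcal H$ be the space of finite endomorphisms of the fiber of $\cB$ with degree map $M$. The variables on an extremal ray generate an invariant subring. An endomorphism is finite exactly when it is finite on this subring and modulo these variables. Repeating this reduces finiteness to the case of a single ray. There, after substituting a suitable power for each variable, finiteness is the nonvanishing of a resultant. So $\mathcal H$ is affine.

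Over $\mathcal H$, the universal map \eqref{eq: injection} is injective on fibers, since the Jacobian is nonzero. It therefore has a retraction. By averaging, we make the retraction equivariant for the torus which scales the source and target variables. As $\cB$ is split, $\bar\ph$ is a section of a bundle with fiber $\mathcal H$ and with this torus as structure group. This gives the retraction over $A$.

Iterate so that $\ph(\fn)\subseteq\fn^2$. Suppose that we have an isomorphism of $\cS$-algebras $\cR/\fn^j\cR\cong(\cS/\fn^j)\otimes\cB$, with $j\geq1$. Its local lifts modulo $\fn^{j+1}$ differ by a cocycle $o$ with values in the degree-zero part of $(\fn^j/\fn^{j+1})\otimes\Der\cB$.

Modulo $\fn^{j+1}$, the map $\ph$ factors through $g^*(\cR/\fn^j\cR)$. So the $\ph(y_i)$ are globally defined modulo $\fn^{j+1}$. Express them in each local lift and take the component in $(\fn^j/\fn^{j+1})\otimes\cB$, which makes sense because $\cS$ is split. The coboundary of this cochain is the image of $o$ under \eqref{eq: injection}. Applying the retraction shows that $o$ is a coboundary. So the isomorphism lifts. For large $j$ the ideal $\fn^j\cR$ vanishes in the degrees of the variables, and we get $\cR\cong\cS\otimes\cB$.

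\medskip\noindent\textbf{Step 2.} We reduce to rank one with $\theta=0$ on the geometric generic fiber.

In rank at least two, an extremal ray gives $\cS$. In rank one, put $K=\bC(A)$ and extend $g^*$ to an automorphism $\sigma$ of $\overline K\cong\bC$. Then $\cR_{\overline K}$ is admissible. If $\theta>0$, Theorem~\ref{thm: cone} gives an invariant coordinate subring $S$.

The rings $\sigma^*S$ and $S$ determine each other through $\ph$, by algebraic closure and by inverse image. So they have the same field of definition over $K$. The cover of $A$ defined by this field is therefore isomorphic to its pullback by $g$, and it is \'etale by \eqref{eq: open}. After base change and iteration, $S$ is defined over $K$.

Let $\cS\subset\cR$ be its saturated extension, and let $U$ be the open set where $\cS$ is a bundle of coordinate subrings. Locally over $U$, vector fields on $A$ lift to derivations $\delta$ of degree zero preserving $\cS$. The normalized trace of $\delta\circ\ph$ is a lift to $g^*\cR$ preserving $g^*\cS$. The flows of these lifts show that $g^*\cS$ is locally constant. Hence $g(U)\subseteq U$, so $U=A$, and Step~1 applies.

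\medskip\noindent\textbf{Step 3.} We treat the case $\theta=0$.

Let $\pi:X=\Proj\cR\to A$, with orbifold divisor $\Delta_X$. The variety $X$ is $\bQ$-factorial, and $\ph$ induces an int-amplified endomorphism $f$. We have
$$K_X+\Delta_X=(f^k)^*(K_X+\Delta_X)+E_k,\qquad E_k\geq0.$$
By \cite[Section~3]{Yosh21}, there is an effective $\bQ$-divisor $\Gamma\equiv-(K_X+\Delta_X)$. Put
$$\Delta=\Delta_X+(\deg f)^{-k}f^k_*(E_k+\Gamma).$$
Then $K_X+\Delta\equiv0$. The log discrepancy of a divisorial valuation $u$ for $(X,\Delta)$ is a weighted mean of $a(u')-u'(\Gamma)$ over the $u'$ with $f^k_*u'=u$. Here $a$ refers to $(X,\Delta_X)$. If $u$ is trivial on $K$, then $a(u')\geq\|u\|/(\theta_kq^k)$, while the mean of $u'(\Gamma)$ is at most $C\|u\|/q^k$. For large $k$, the pair $(X,\Delta)$ is thus klt over the generic point of $A$.

The direct image $\mathcal I\subseteq\cO_A$ of its multiplier ideal is therefore nonzero. Fix a very ample $L$ on $A$. Koll\'ar's vanishing theorem and Castelnuovo--Mumford regularity show that $[m]^*\mathcal I\otimes L^{\dim A+1}$ is globally generated for every $m$. For large $m$, no member of $|L^{\dim A+1}|$ contains a fiber of $[m]$. So $\mathcal I=\cO_A$, and $(X,\Delta)$ is klt.

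A projective klt pair with $K_X+\Delta\equiv0$ becomes a product after an \'etale cover of its Albanese variety \cite[Theorem~0.1]{Amb05}. We may thus assume that $(X,\Delta_X)=(F,\Delta_F)\times A$. By Demazure's construction, $\cR=\bigoplus_m\pi_*\cO_X(\lfloor mH\rfloor)$ for a $\bQ$-divisor $H$ whose fractional part is supported on $\Delta_X$. Up to linear equivalence, $H$ is the sum of a $\bQ$-divisor from $F$ and an integral divisor from $A$. Hence $\cR$ is split.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
We may iterate $f$ until the last step.

\medskip\noindent\textbf{Step 1.} We reduce to a variety of Fano type over its Albanese variety.

The map $f^*$ is bijective on the finite-dimensional space of Weil $\bQ$-divisors modulo $\bQ$-Cartier ones. This space has finitely many chambers, corresponding to the small $\bQ$-factorializations of $X$ \cite{BCHM10}. Normalized pullback of these models shows that $f^*$ permutes the chambers. So an iterate lifts to a small $\bQ$-factorialization $X_0$, and the lift is int-amplified \cite{Meng20}.

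By \cite[Theorems~1.3 and~1.5]{Yosh21}, a further iterate lifts to a quasi-\'etale cover $X_1\to X_0$ whose Albanese morphism $\pi:X_1\to A$ is a fibration of Fano type. With a fixed point as origin, the induced map $g$ on $A$ is an int-amplified isogeny.

\medskip\noindent\textbf{Step 2.} We identify the geometric generic fiber.

This fiber is of Fano type, so it has a finite universal quasi-\'etale cover $F$ \cite{Bra21}. The semilinear endomorphism induced by $f$ lifts to $F$. The group $\Cl(F)$ is free, and the Cox ring $R$ of $F$ is finitely generated, factorial and klt \cite{BCHM10,ADHL15,GOST15}.

A big open subset of $\Spec R$ is the Cox torsor over the simply connected space $F_\reg$. By the Kummer sequence, $\Cl(F)/\ell\to H^2(F_\reg,\bZ/\ell)$ is injective for all $\ell$. So this torsor is simply connected.

Pullback of sections gives a finite endomorphism of $R$. After iteration, $f^*$ scales each functional defining a facet of the effective cone. The factors exceed one, because $f^*H-H$ is ample for an ample $H$. Hence $\Spec R$ is admissible. By Theorem~\ref{thm: cone}, $R$ is polynomial, and $F$ is toric \cite{ADHL15}.

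\medskip\noindent\textbf{Step 3.} We obtain a locally trivial family of toric varieties.

The toric variety $F$ is defined over $\bC$. So is every finite subgroup of its automorphism group, up to conjugacy. Thus $\pi$ is \'etale locally trivial over a dense open set. Let $U\neq\emptyset$ be the open set where $\pi_*T_{X_1}\to T_A$ is surjective. Taking normalized traces along the finite map $X_1\to X_1\times_{A,g}A$, as in \cite[Lemma~3.2]{JL26}, gives $g(U)\subseteq U$. So $U=A$, and $\pi$ is analytically locally trivial.

It follows that $\pi_1((X_1)_\reg)$ is an extension of $\pi_1(A)$ by a finite group. For divisible $m$, the subgroup generated by all $m$-th powers is torsion-free, of finite index, and stable under every endomorphism. Let $X_2\to X_1$ be the corresponding cover. Then $f$ lifts to $X_2$. After replacing $A$ by an isogenous variety, $X_2\to A$ is locally trivial with fiber $F$. It is so also in the \'etale topology, because the relative Isom scheme is smooth over $A$.

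\medskip\noindent\textbf{Step 4.} We split the family.

We follow \cite[Propositions~4.1 and~4.2]{JL26}, with $\Cl(F)$ in place of the Picard group. After pullback by a multiplication map, the structure group reduces to $\mathrm{Aut}^0(F)$. It then lifts to the graded automorphism group of $R$, because the obstruction consists of Brauer classes, which a further multiplication map kills. This gives a polynomial bundle $\cR$, the relative Cox algebra.

A divisor class which is trivial on the fibers comes from $A$. So $f$ induces an expanding endomorphism of $\cR$. By Proposition~\ref{prop: bundle}, we may assume that $\cR$ is split. Its transition maps are then diagonal, and they act on $F$ through the torus $T$. Thus $X_2\cong P\times^TF$.

\medskip\noindent\textbf{Step 5.} We return to $X$ and the original $f$.

The group $\Pi=\pi_1(X_\reg)=\pi_1((X_0)_\reg)$ contains $\pi_1((X_2)_\reg)=\pi_1(A)$ with finite index. For divisible $m$, the $m$-th powers in $\Pi$ generate a normal subgroup of finite index inside this lattice. It is stable under $f_*$, so $f$ lifts to the corresponding Galois cover $\widetilde X\to X$.

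After a last isogeny, $X_2\to\widetilde X$ is a small contraction. It is a morphism over $A$, since $\widetilde X$ has rational singularities. Locally over $A$, the pullback of an ample line bundle on $\widetilde X$ comes from a nef line bundle on $F$. This line bundle defines a toric contraction $F\to F'$, and $\widetilde X\cong P\times^TF'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: smooth}]
The cover $\widetilde X\to X$ is \'etale by purity. Its group $G$ acts on $A$. This action is free, because a smooth toric variety has $\chi(\cO)=1$ and so admits no free action of a nontrivial finite group; see \cite[Lemma~2.5]{JL26}. Put $C=A/G$. Then $\widetilde X=X\times_CA$, and $h:X\to C$ is smooth with toric fibers. Since $C$ contains no rational curves, $h$ is the maximal rationally connected fibration and $f$ descends to $C$. The descended map is int-amplified \cite[Lemma~3.4]{Meng20}. It is \'etale because it lifts to $A$.
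\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: rc}]
A quasi-\'etale cover of a variety of Fano type is of Fano type, so $A$ is a point in Theorem~\ref{thm: main}. A rationally connected manifold is simply connected, so there also $\widetilde X=X$. In Picard number one, every endomorphism of degree greater than one is int-amplified, and the only smooth projective toric varieties are projective spaces.
\end{proof}

The last example shows that the base change in Theorem~\ref{thm: smooth} is needed even to obtain a relative toric boundary.

\begin{example}\label{ex: boundary}
Let $G\subset\mathrm{PGL}_2(\bC)$ be the octahedral group, which preserves the zeros of $b=xy(x^4-y^4)$. The map $\varrho=[\partial b/\partial y:-\partial b/\partial x]$ is a $G$-equivariant endomorphism of $\bP^1$ of degree five.

Let $E$ be an elliptic curve. Let each cyclic subgroup $\Gamma\subseteq G$ act faithfully on $E$ by translations, and put $A=\prod_\Gamma\mathrm{Map}_\Gamma(G,E)$. Then $A$ is a product of copies of $E$. The group $G$ acts freely on $A$, because $\Gamma$ acts freely on the corresponding factor. This action commutes with $[25]$, since $25\equiv1\pmod{|G|}$. Hence $[25]\times\varrho$ descends to an int-amplified endomorphism of the smooth variety $X=(A\times\bP^1)/G$.

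A relative toric boundary for $X\to A/G$ would pull back to a $G$-invariant \'etale bisection of $A\times\bP^1\to A$. The space of unordered pairs of distinct points of $\bP^1$ is affine, so this bisection would be constant. But $G$ preserves no pair of points. Thus $X\to A/G$ is not a toric fibration in the sense of \cite[Definition~2.19]{JL26}.
\end{example}

\begin{thebibliography}{ELMNP09}\small

\bibitem[Amb05]{Amb05} F.~Ambro, \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. 141 (2005).
\bibitem[Ame03]{Ame03} E.~Amerik, \emph{On endomorphisms of projective bundles}, Manuscripta Math. 111 (2003).
\bibitem[ADHL15]{ADHL15} I.~Arzhantsev, U.~Derenthal, J.~Hausen, A.~Laface, \emph{Cox rings}, Cambridge Univ. Press, 2015.
\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
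\bibitem[Blu18]{Blu18} H.~Blum, \emph{Existence of valuations with smallest normalized volume}, Compos. Math. 154 (2018).
\bibitem[BC11]{BC11} S.~Boucksom, H.~Chen, \emph{Okounkov bodies of filtered linear series}, Compos. Math. 147 (2011).
\bibitem[BFJ09]{BFJ09} S.~Boucksom, C.~Favre, M.~Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. 18 (2009).
\bibitem[Bra21]{Bra21} L.~Braun, \emph{The local fundamental group of a Kawamata log terminal singularity is finite}, Invent. Math. 226 (2021).
\bibitem[ELMNP09]{ELMNP09} L.~Ein, R.~Lazarsfeld, M.~Musta\c t\u a, M.~Nakamaye, M.~Popa, \emph{Restricted volumes and base loci of linear series}, Amer. J. Math. 131 (2009).
\bibitem[Fakh03]{Fakh03} N.~Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. 18 (2003).
\bibitem[FG12]{FG12} O.~Fujino, Y.~Gongyo, \emph{On canonical bundle formulas and subadjunctions}, Michigan Math. J. 61 (2012).
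\bibitem[GOST15]{GOST15} Y.~Gongyo, S.~Okawa, A.~Sannai, S.~Takagi, \emph{Characterization of varieties of Fano type via singularities of Cox rings}, J. Algebraic Geom. 24 (2015).
\bibitem[HMX14]{HMX14} C.~Hacon, J.~McKernan, C.~Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. 180 (2014).
\bibitem[HN11]{HN11} J.-M.~Hwang, N.~Nakayama, \emph{On endomorphisms of Fano manifolds of Picard number one}, Pure Appl. Math. Q. 7 (2011).
\bibitem[JL26]{JL26} Z.~Jiang, Y.~Luo, \emph{Varieties admitting polarized Galois endomorphisms}, arXiv:2610.05248.
\bibitem[JM12]{JM12} M.~Jonsson, M.~Musta\c t\u a, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).
\bibitem[Kal06]{Kal06} D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).
\bibitem[KT25]{KT25} T.~Kawakami, B.~Totaro, \emph{Endomorphisms of varieties and Bott vanishing}, J. Algebraic Geom. 34 (2025).
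\bibitem[KMM87]{KMM87} Y.~Kawamata, K.~Matsuda, K.~Matsuki, \emph{Introduction to the minimal model problem}, Adv. Stud. Pure Math. 10 (1987).
\bibitem[Keb13]{Keb13} S.~Kebekus, \emph{Pull-back morphisms for reflexive differential forms}, Adv. Math. 245 (2013).
\bibitem[KPSW00]{KPSW00} S.~Kebekus, T.~Peternell, A.~Sommese, J.~Wi\'sniewski, \emph{Projective contact manifolds}, Invent. Math. 142 (2000).
\bibitem[KM98]{KM98} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[LX18]{LX18} C.~Li, C.~Xu, \emph{Stability of valuations: higher rational rank}, Peking Math. J. 1 (2018).
\bibitem[Meng20]{Meng20} S.~Meng, \emph{Building blocks of amplified endomorphisms of normal projective varieties}, Math. Z. 294 (2020).
\bibitem[MZZ22]{MZZ22} S.~Meng, D.-Q.~Zhang, G.~Zhong, \emph{Non-isomorphic endomorphisms of Fano threefolds}, Math. Ann. 383 (2022).
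\bibitem[MZ24]{MZ24} S.~Meng, G.~Zhong, \emph{Kawaguchi--Silverman conjecture for int-amplified endomorphism}, arXiv:2408.00566.
\bibitem[MYY24]{MYY24} J.~Moraga, J.~I.~Y\'a\~nez, W.~Yeong, \emph{Polarized endomorphisms of log Calabi--Yau pairs}, arXiv:2406.18092.
\bibitem[MYY25]{MYY25} J.~Moraga, J.~I.~Y\'a\~nez, W.~Yeong, \emph{Polarized endomorphisms of Fano varieties with complements}, arXiv:2401.15506.
\bibitem[Nak02]{Nak02} N.~Nakayama, \emph{Ruled surfaces with non-trivial surjective endomorphisms}, Kyushu J. Math. 56 (2002).
\bibitem[Nak04]{Nak04} N.~Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.
\bibitem[Nam01]{Nam01} Y.~Namikawa, \emph{Extension of 2-forms and symplectic varieties}, J. Reine Angew. Math. 539 (2001).
\bibitem[PS89]{PS89} K.~Paranjape, V.~Srinivas, \emph{Self maps of homogeneous spaces}, Invent. Math. 98 (1989).
\bibitem[Xu20]{Xu20} C.~Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020).
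\bibitem[XZ21]{XZ21} C.~Xu, Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021); arXiv:2005.08303.
\bibitem[XZ25]{XZ25} C.~Xu, Z.~Zhuang, \emph{Stable degenerations of singularities}, J. Amer. Math. Soc. 38 (2025).
\bibitem[Yosh21]{Yosh21} S.~Yoshikawa, \emph{Structure of Fano fibrations of varieties admitting an int-amplified endomorphism}, Adv. Math. 391 (2021); arXiv:2002.01257.
\bibitem[Yosh26]{Yosh26} S.~Yoshikawa, \emph{Construction of log Calabi--Yau boundaries from int-amplified endomorphisms}, arXiv:2610.09437.

\end{thebibliography}

\end{document}
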